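\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\DD{\Delta^{m-1}\times\Delta^{n-1}}
\def\DZ{\Delta^{\Z}(m,n-1)}
\def\bj{{\bar j}}
\def\bc{{\bar c}}
\def\Cat{\mathrm{Cat}}
\def\Tri{\mathrm{Tri}}
\def\Sub{\mathrm{Sub}}
\def\Vol{\mathrm{Vol}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Number of Triangulations of a Product of Two Simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Cat(m,n)=\frac1{m+n}\binom{m+n}{m}$. We prove that $\DD$ has $2^{\Theta(\Cat(m,n))}$ triangulations, uniformly in $m,n\geq3$. When $m$ and $n$ tend to infinity, at arbitrary rates, it has $2^{(1+o(1))\Cat(m,n)}$ triangulations and $3^{(1+o(1))\Cat(m,n)}$ polyhedral subdivisions. The same two formulas count trianguloids and tropical oriented matroids, respectively.
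\end{abstract}

\maketitle

\section{Introduction}

The problem of understanding all triangulations of $\DD$ has a long history; see \cite[Section~7.3.D]{GKZ}, \cite{DL}, and \cite[Section~6.2]{DRS}. Many equivalent descriptions are now available, including \emph{fine mixed subdivisions} of $n\Delta^{m-1}$ \cite{Santos}, generic \emph{tropical oriented matroids} \cite{AD,OYtom}, and \emph{matching ensembles} \cite{OYmatching}. Galashin, Nenashev, and Postnikov \cite{GNP} gave a description by local axioms, in terms of \emph{trianguloids}. They deduced that a triangulation is determined by the bijection that it induces \cite{Postnikov} between the lattice points of two dilated simplices; see also \cite{LS}.

These descriptions do not tell us how many triangulations there are. For $m=2$ the answer is $n!$. For $m=3$, Santos \cite{Santos} found the asymptotics of its logarithm using lozenge tilings, and for every fixed $m\geq3$ he proved the lower bound $2^{\Omega(n^2)}$. The logarithm of the number of \emph{regular} triangulations was recently determined to first order, for fixed $m$, in \cite{ACGG}. As far as we know, the order of magnitude of the logarithm of the number of all triangulations was not known for any fixed $m\geq4$, nor for $m=n$.

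We determine this order of magnitude for all $m,n\geq 3$, and we find the leading constant whenever both parameters grow. The answer is the rational Catalan number. For example, the binary logarithm of the number of triangulations of $\Delta^{m-1}\times\Delta^{m}$ is asymptotic to the $m$-th Catalan number. The same argument counts all polyhedral subdivisions, with the base $2$ replaced by $3$.

\subsection*{Outline}
Section~\ref{sec:prelim} collects basic facts about subdivisions. The results are stated in Section~\ref{sec:main} and compared with earlier work in Section~\ref{sec:motivation}. The lower bound is proved in Section~\ref{sec:lower}.

The remaining sections deal with upper bounds. In Section~\ref{sec:cycles} we encode a subdivision by its behavior on certain cycles, and in Section~\ref{sec:order} we use this to prove Theorem~\ref{thm:order}. Section~\ref{sec:packing} contains the packing inequality responsible for the sharp constant. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}.

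\section{Preliminaries}\label{sec:prelim}

Throughout, $3\leq m\leq n$, and all implied constants are absolute. The vertices of the complete bipartite graph $K_{m,n}$ are the \emph{rows} $[m]=\{1,\dots,m\}$ and the \emph{columns} $[\bar n]=\{\bar1,\dots,\bar n\}$. A \emph{graph} is a set $H$ of edges of $K_{m,n}$, and $V(H)$ is the set of their endpoints. We write $H+e$ for adding an edge, and $H-e$ or $H-p$ for deleting an edge $e$ or all edges at a vertex $p$. The \emph{size} of a matching or of a cycle is its number of rows. A cycle $Z$ has two perfect matchings, usually denoted $M^0$ and $M^1$.

For $y\in\R^{m\times n}$, let $\partial y\in\R^{m+n}$ be the vector of its row and column sums. Thus $\partial 1_H$ is the degree vector of a graph $H$. The vertices of $\DD$ are the points $\partial 1_{\{e\}}$ for the edges $e$ of $K_{m,n}$. A \emph{subdivision} $\sigma$ is a polyhedral complex with union $\DD$ whose vertices are these points. We identify each polytope of $\sigma$ with the graph formed by its vertices, and call this graph a \emph{cell}.

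\begin{definition}
A graph is \emph{allowed} in $\sigma$ if it is contained in a cell of $\sigma$.
\end{definition}

Affinely independent sets correspond to forests, and affinely spanning sets to connected spanning graphs \cite[Lemma~6.2.8]{DRS}. So $\sigma$ is a \emph{triangulation} exactly when no cycle is allowed. For nonempty $I\subset[m]$ and $J\subset[\bar n]$, the intersections of the cells with $I\times J$ are cells, and they subdivide a face of $\DD$. We call the maximal ones the \emph{maximal cells of $I\times J$}. They are the connected cells with vertex set $I\cup J$.

The next three lemmas concern a fixed subdivision. For triangulations they are standard: compare \cite[Section~12]{Postnikov}, \cite{OYmatching}, and the linkage axiom of \cite{SZ}. We include proofs since we need arbitrary subdivisions.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $y,y'\geq0$ satisfy $\partial y=\partial y'$. If $\supp y'$ is allowed, then every cell containing $\supp y$ contains $\supp y'$.
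\end{lemma}
\begin{proof}
Take cells $C\supset\supp y$ and $C'\supset\supp y'$. After scaling, $\partial y'$ lies in both polytopes, and hence in their common face. A face that contains a positive convex combination of vertices contains all of these vertices.
\end{proof}

We mostly apply this to two matchings with the same vertex set. In particular, a cycle is allowed as soon as both of its perfect matchings are.

\begin{lemma}\label{lem:matchings}\leavevmode
\begin{enumerate}
\item If $|I|=|J|$, then some perfect matching on $I\cup J$ is allowed.
\item A graph is allowed if and only if all matchings in it are allowed. Thus a subdivision is determined by its allowed matchings.
\item If $M,M'$ are allowed matchings and the symmetric difference of $V(M)$ and $V(M')$ has two elements, then $M\cup M'$ is allowed.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A cell containing the barycenter of the face $I\times J$ contains the support of a doubly stochastic matrix, and hence a perfect matching.

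For the other parts, view a matrix as a flow in which positive entries go from rows to columns.

(2) Suppose that all matchings in $H$ are allowed. Choose $y\geq0$ supported in a cell $C$ with $\partial y=\partial1_H$. If $e\in H\setminus C$, then the circulation $1_H-y$ contains a directed cycle through $e$. One perfect matching of this cycle lies in $C$, and the other lies in $H$ and contains $e$. Exchange gives $e\in C$, a contradiction.

(3) Put $\delta=\partial1_{M'}-\partial1_M$. For small $\varepsilon>0$, the cone over some cell $C$ contains both $\partial1_M$ and $\partial1_M+\varepsilon\delta$. By exchange, $M\subset C$. Write the second point as $\partial y$ with $y\geq0$ supported in $C$. The flow $y-1_M$ has one source and one sink, so it contains a directed path between them. The forward edges of this path lie in $C$ and its backward edges lie in $M$. If $z$ is its signed indicator, then $1_M+z$ is nonnegative and supported in $C$, and $\partial(1_M+z)=\partial1_{M'}$. By exchange, $M'\subset C$.
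\end{proof}

For an allowed tree $T$ with row set $I$ and a column $\bc\notin V(T)$, put
\[R_\bc(T):=\{i\in I\mid T+(i,\bc)\text{ is allowed}\}.\]

\begin{lemma}\label{lem:trees}
Let $C$ be a cell containing $T$ and an edge from $\bc$ to $I$, for instance a maximal cell of $I\times[\bar n]$ containing $T$.
\begin{enumerate}
\item The set of rows in $I$ adjacent to $\bc$ in $C$ is $R_\bc(T)$. In particular, $R_\bc(T)\neq\emptyset$.
\item Suppose that $T$ is a path whose ends are rows. For $i\in I$, let $T^i\subset T$ be the matching that covers all vertices except $i$. Then $C$ contains every allowed perfect matching on $V(T)\cup\{\bc\}$, and $i\in R_\bc(T)$ if and only if $T^i+(i,\bc)$ is allowed.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(3)] two allowed trees with the same vertex set and the same degrees at all rows (or at all columns) lie in the same cells.
\end{enumerate}
\end{lemma}
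\begin{proof}
(1) Let $(i',\bc)\in C$ with $i'\in I$. Clearly $i'\in R_\bc(T)$. For any other $i\in R_\bc(T)$, exchange along the cycle in $T+(i,\bc)+(i',\bc)$ gives $(i,\bc)\in C$.

(2) The cell $C$ contains the perfect matching $T^{i'}+(i',\bc)$. Apply exchange and (1).

(3) For a tree $T$ and a row $i$, let $F_i(T)$ consist of the first edges of the paths from the columns to $i$. The degree vector of $F_i(T)$ depends only on $i$, the vertex set, and the row degrees of $T$. Since $T=\bigcup_iF_i(T)$, the claim follows by exchange. The case of columns is symmetric.
\end{proof}

Let $\DZ$ be the set of $b\in\Z_{\geq0}^m$ with coordinate sum $n-1$. By Lemma~\ref{lem:trees}(3), all allowed spanning trees of $K_{m,n}$ with row degrees $(b_1+1,\dots,b_m+1)$ lie in one maximal cell of $\sigma$. We denote it by $C_b(\sigma)$, and use this notation only after exhibiting such a tree.

\section{Main results}\label{sec:main}

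Let $\Tri(m,n)$ and $\Sub(m,n)$ be the numbers of triangulations and of subdivisions of $\DD$. Set
\[\Cat=\Cat(m,n):=\frac1{m+n}\binom{m+n}{m},\qquad \Vol:=|\DZ|=\binom{m+n-2}{m-1}.\]
We do not assume that $m$ and $n$ are coprime, so $\Cat$ need not be an integer. The number $\Vol$ is the normalized volume of $\DD$, and
\begin{equation}\label{eq:kappa}
\Vol=\kappa\cdot\Cat,\qquad\text{where}\quad\kappa:=\frac{mn}{m+n-1}\in[m/2,m].
\end{equation}

\begin{theorem}\label{thm:order}
There is an absolute constant $K$ such that for all $3\leq m\leq n$,
\[\tfrac1{10}\Cat(m,n)\leq\log_2\Tri(m,n)\leq\log_2\Sub(m,n)\leq K\cdot\Cat(m,n).\]
\end{theorem}

Thus for each fixed $m\geq3$, the logarithm of the number of triangulations has order $n^{m-1}$. Our main theorem identifies the constant for large $m$.

\begin{theorem}\label{thm:sharp}
Uniformly in $3\leq m\leq n$, we have
\begin{align*}
\log_2\Tri(m,n)&=\bigl(1+O(m^{-1/4}\log m)\bigr)\,\Cat(m,n),\\
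\log_3\Sub(m,n)&=\bigl(1+O(m^{-1/4}\log m)\bigr)\,\Cat(m,n).
\end{align*}
In particular, $\log_2\Tri(n,n)\sim 4^n/(2\sqrt\pi\,n^{3/2})$.
\end{theorem}

The lower bounds in both theorems come from an explicit construction.

\begin{proposition}\label{prop:lower}
Both $\log_2\Tri(m,n)$ and $\log_3\Sub(m,n)$ are at least
\[\sum_{k\geq3}\frac1k\binom{m-1}{k-1}\binom{n-1}{k-1}=\Cat(m,n)-1-\frac{(m-1)(n-1)}2.\]
\end{proposition}

\begin{remark}
Theorem~\ref{thm:order} fails for $m=2$, where $\Tri(2,n)=n!$. For $m=3$, the result of \cite{Santos} says that $\log_2\Tri(3,n)/\Cat(3,n)$ tends to $1.398\ldots$ as $n\to\infty$, so the error in Theorem~\ref{thm:sharp} need not vanish when $m$ stays fixed. We do not determine the exact constant for fixed $m\geq4$.
\end{remark}

\section{Motivation}\label{sec:motivation}

This section is informal, and nothing in it is used in the proofs.

\subsection{Trianguloids, bijections, and tropical oriented matroids}
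By \cite[Section~3]{GNP}, $\Tri(m,n)$ is the number of trianguloids. It is also the number of bijections between the lattice points of $(n-1)\Delta^{m-1}$ and of $(m-1)\Delta^{n-1}$ that come from triangulations. The resulting bound $\Tri(m,n)\leq\Vol!$ spends about $\log_2\Vol$ bits on each maximal simplex. By~\eqref{eq:kappa} and Theorem~\ref{thm:sharp}, the true cost for large $m$ is about $\frac1m+\frac1n$ bits per simplex.

By \cite{AD,OYtom,Horn}, $\Sub(m,n)$ counts the tropical oriented matroids of $n$ tropical pseudohyperplanes in dimension $m-1$, and $\Tri(m,n)$ counts the generic ones. Realizable ones correspond to regular subdivisions, and there are only $2^{O(m^2n\log n)}$ regular triangulations \cite{Santos}. For $m=n$, the number of all triangulations is doubly exponential in $n$.

\subsection{Flips and Dedekind's problem}
A flip on a cycle of size $k$ changes at least $k$ maximal simplices, and most pairs $(I,J)$ with $|I|=|J|$ have $|I|\approx\kappa$. This suggests that there is room for about $\Vol/\kappa=\Cat$ independent flips. Theorem~\ref{thm:sharp} says that one such family of flips accounts for the number of all triangulations, on the logarithmic scale. It is thus an analog of Kleitman's solution \cite{Kleitman} of Dedekind's problem.

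Several ideas below are borrowed. The pigeonhole step in Section~\ref{sec:lower} follows the constructions of matroids and codes in \cite{Knuth,GS}. The height function used there is a cost for optimal transport on a circle, as in \cite{DSS}, and cyclically shifted lattice paths already appear in the Dyck path triangulations of \cite{CPS}. The branching in Section~\ref{sec:sharp} is the container method of Kleitman and Winston \cite{KW}, which was applied to antichains in \cite{BTW} and to matroids in \cite{BPP}. Here there is no graph or poset given in advance to which this method could be applied. Most of our work consists of constructing a substitute and proving Proposition~\ref{prop:packing}, which plays the role of Sperner's theorem.

\section{From lattice paths to subdivisions}\label{sec:lower}

In this section we identify rows with $\Z/m\Z$ and columns with $\Z/n\Z$. A \emph{periodic path} is a weakly increasing integer sequence $P=(j_i)_{i\in\Z}$ with $j_{i+m}=j_i+n$. Its \emph{area} is $j_0+\dots+j_{m-1}$. Call $i$ a \emph{jump} if $j_{i-1}<j_i$. If there are $k\geq3$ jumps modulo $m$, then the points $(i,j_{i-1})$ and $(i,j_i)$, for all jumps $i$, project to the edges of a cycle $Z(P)$ of size $k$.

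Up to adding a multiple of $n$ to all terms, a periodic path with $k$ jumps is specified by its $k$ jumps modulo $m$, its $k$ values modulo $n$, and the choice of $j_0$ among these values. For $k\geq3$ the cycle $Z(P)$ determines these data, because two cyclically consecutive jumps have a unique common neighbor in it. Adding $n$ to all terms changes the area by $mn$. Hence there is an integer $A$ such that the paths of area $A$ give at least
\begin{equation}\label{eq:count}
\frac1{mn}\sum_{k\geq3}k\binom mk\binom nk=\sum_{k\geq3}\frac1k\binom{m-1}{k-1}\binom{n-1}{k-1}
\end{equation}
distinct cycles. By Vandermonde's identity, the same sum over all $k\geq1$ equals $\Cat$.

Put $\theta=mn/2-A$ and $\gamma(i,j)=(ni-mj-\theta)^2$ for $(i,j)\in\Z^2$. Give each edge of $K_{m,n}$ the height equal to the minimum of $\gamma$ over its lifts to $\Z^2$, and let $\sigma_A$ be the resulting regular subdivision. Its cells are the projections of the sets where equality holds in the valid systems of inequalities
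\begin{equation}\label{eq:support}
\varphi(i)+\psi(j)\leq\gamma(i,j)\quad\text{for all }(i,j)\in\Z^2,
\end{equation}
where $\varphi$ has period $m$ and $\psi$ has period $n$.

\begin{lemma}\label{lem:cylinder}
Each cell of $\sigma_A$ contains at most one cycle. The cycles $Z(P)$ for paths $P$ of area $A$ are allowed in $\sigma_A$.
\end{lemma}
\begin{proof}
The difference
\[\gamma(i+1,j)-\gamma(i,j)=n(2ni+n-2mj-2\theta)\]
is strictly decreasing in $j$. So equality in~\eqref{eq:support} cannot hold at both $(i,j)$ and $(i',j')$ when $i<i'$ and $j>j'$. Thus $i+j$ is injective on the equality set. This set is invariant under translation by $(m,n)$, so every cell has at most $m+n$ edges. Maximal cells are connected and spanning, and the first claim follows.

Given $P$ of area $A$, define $\varphi$ by $\varphi(0)=0$ and $\varphi(i+1)-\varphi(i)=\gamma(i+1,j_i)-\gamma(i,j_i)$. These increments have period $m$, and their sum over a period is $mn(mn-2A-2\theta)=0$. So $\varphi$ has period $m$, and $\psi(j):=\min_i(\gamma(i,j)-\varphi(i))$ has period $n$. When $i$ increases by one, $\gamma(i,j)-\varphi(i)$ changes by $2mn(j_i-j)$. Therefore the minimum is attained whenever $j_{i-1}\leq j\leq j_i$, and the corresponding cell contains $Z(P)$.
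\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
For each cycle $Z$ allowed in $\sigma_A$, fix one of its perfect matchings and choose $\varepsilon_Z\in\{-1,0,1\}$. Subdivide each cell containing $Z$ using height $\varepsilon_Z$ on this matching and $0$ elsewhere. A common face of two cells is either a simplex or contains the unique cycle of both, so these subdivisions fit together. If $\varepsilon_Z=0$, then $Z$ stays allowed. Otherwise exactly one of its perfect matchings is allowed, depending on the sign. Thus different choices give different subdivisions, and the choices without zeros give triangulations. Now use~\eqref{eq:count}.
\end{proof}

\section{From subdivisions to cycles}\label{sec:cycles}

Fix integers $2\leq s<t\leq\max(s+1,5s/4)$. A matching or a cycle is \emph{short} if its size is at most $s$.

\begin{definition}
An \emph{$s$-family} is a nonempty set $\F$ of subdivisions that all allow the same short matchings. A graph is \emph{possible} if it is allowed in some $\sigma\in\F$, and \emph{certain} if it is allowed in every $\sigma\in\F$.
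\end{definition}

Fix an $s$-family $\F$. A short possible matching is certain. Hence a short cycle is certain as soon as each of its perfect matchings is possible. A \emph{chord} of a cycle $Z$ is an edge outside $Z$ that joins two vertices of $Z$. It forms a smaller cycle with each of the two arcs of $Z$ between its ends.

\begin{definition}
A cycle $Z$ is \emph{free} if every matching in $Z$ is possible and $Z$ is not certain. A chord is a \emph{shortcut} if one of the two cycles that it forms is short and certain. A free cycle without shortcuts is \emph{reduced}. The \emph{value} of a cycle at $\sigma\in\F$ is the set of its perfect matchings that are allowed in $\sigma$.
\end{definition}

A free cycle is not short, and its value is not constant on $\F$.

\begin{lemma}\label{lem:values}
Let $Z$ be a free cycle of size $k\leq t$, and let $\sigma\in\F$.
\begin{enumerate}
\item The value of $Z$ at $\sigma$ is nonempty.
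\item If $Z$ is reduced, then this value determines which perfect matchings on $V(Z)$ are allowed in $\sigma$.
\item If $Z$ is reduced and $k=s+1$, then for each column $\bj$ of $Z$ the path $L=Z-\bj$ is a cell of $\sigma$, and $R_\bj(L)$ consists of one or both of its ends.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $k=s+1$, and write $V(Z)=I\cup J$. All matchings in $L=Z-\bj$ are short, so $L$ is certain. Let $C$ be a maximal cell of $I\times J$ containing $L$. It has an edge at $\bj$. If this edge is a chord of $Z$, then either cycle that it forms has one perfect matching in $C$, while the other is a short matching in $Z$. So, by exchange, $C$ contains an edge of $Z$ at $\bj$ in any case. Thus $C$ contains a spanning path of $Z$, which proves (1). Any chord of $Z$ in $C$ forms a short allowed cycle with this path, and so it is a shortcut. If $Z$ is reduced, we get $C\subset Z$. Now (2) and (3) follow from Lemma~\ref{lem:trees}.

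Next let $k\leq5s/4$, and let $M$ be any allowed perfect matching on $V(Z)$. Call a cycle \emph{alternating} if one of its perfect matchings lies in $M$ and the other in $Z$. A short alternating cycle $Y$ is certain and is not contained in $Z$. Switching $M$ along $Y$ therefore gives an allowed matching with fewer edges outside $Z$. Repeat this until there are no short alternating cycles. We claim that now $M\subset Z$.

Suppose not. For $\alpha=0,1$, the symmetric difference of $M$ and $M^\alpha$ contains an alternating cycle, so $|M\cap M^\alpha|<k-s$. Thus $|M\cap Z|<2(k-s)$. Let $Y$ be a smallest alternating cycle, of size $r>s$. No edge of $Z$ is a chord of $Y$, since it would form a smaller alternating cycle. So $Y$ contains all edges of $Z$ with both ends in $V(Y)$, and there are at least $2k-4(k-r)$ of them. At most $r$ of these lie outside $M$. Hence
\[|M\cap Z|\geq3r-2k>3s-2k\geq2(k-s),\]
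a contradiction. We have shown that the allowed perfect matchings on $V(Z)$ are exactly those obtained from members of the value of $Z$ by switching along short certain cycles. Together with Lemma~\ref{lem:matchings}(1), this proves (1) and (2).
\end{proof}

\begin{lemma}\label{lem:reduction}
For each free cycle $Z$ of size at most $t$ there is a reduced cycle $Z_*$ with $V(Z_*)\subset V(Z)$ such that the values of $Z$ and $Z_*$ determine each other on $\F$.
\end{lemma}
We call $Z_*$ a \emph{reduction} of $Z$.
\begin{proof}
Let $f$ be a shortcut, and let $B$ be an arc such that $B+f$ is a short certain cycle. We may assume that the first and last edges of $B$ are in $M^0$. The matchings $M^0\cap B$ and $(M^1\cap B)+f$ lie in the same cells. Consider the cycle $Z_*=(Z\setminus B)+f$, with perfect matchings $M_*^0=(M^0\setminus B)+f$ and $M_*^1=M^1\setminus B$.

A cell containing $M^\alpha$ contains $M_*^\alpha$. If $Z_*$ is allowed, then such a cell contains $Z_*$, hence a perfect matching of $B+f$, hence all of $Z$. Since some $M^\alpha$ is always allowed, it follows that $M_*^\alpha$ is allowed exactly when $M^\alpha$ is.

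If a matching $N\subset Z_*$ contains $f$, then $(N-f)\cup(M^0\cap B)$ is a matching in $Z$, and any cell containing it contains $N$. So all matchings in $Z_*$ are possible, and $Z_*$ is free. It is smaller than $Z$, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lem:minimal}
Let $M'$ be a possible matching which is not allowed in $\sigma\in\F$, but all of whose proper subsets are. Then $M'$ is a perfect matching of a free cycle.
\end{lemma}
\begin{proof}
Let $M$ be a perfect matching on $V(M')$ allowed in $\sigma$. If $Z=M\cup M'$ were not a single cycle, then exchange along each of its cycles would put $M'$ in a cell containing $M$. So $Z$ is a cycle, and it is not allowed in $\sigma$. For each $e\in M'$, the graph $Z-e=M\cup(M'-e)$ is allowed by Lemma~\ref{lem:matchings}(3). Every matching in $Z$ other than $M'$ lies in one of these graphs.
\end{proof}

\begin{definition}
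A \emph{variable} of $\F$ is the vertex set of a reduced cycle of size at most $t$. The set of variables is denoted by $X(\F)$. The \emph{value} of a variable $x$ at $\sigma$ is the set of perfect matchings on $x$ allowed in $\sigma$.
\end{definition}

By Lemma~\ref{lem:values}, the value of a variable and the value of any reduced cycle on it determine each other. So a variable takes two or three values on $\F$, and exactly two if $\F$ consists of triangulations. If $\emptyset\neq\F'\subset\F$ and $s,t$ are kept fixed, then the shortcuts do not change. Therefore $X(\F')\subset X(\F)$, and a variable that is constant on $\F'$ does not belong to $X(\F')$.

\begin{corollary}\label{cor:encoding}
If every variable has the same value at $\sigma,\sigma'\in\F$, then $\sigma$ and $\sigma'$ allow the same matchings of size at most $t$.
\end{corollary}
\begin{proof}
Apply Lemmas~\ref{lem:minimal} and~\ref{lem:reduction} to a smallest matching allowed in only one of them.
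\end{proof}

A \emph{line of size $k$} is a set of $k$ rows and $k-1$ columns. A variable \emph{lies on} a line if it is obtained from it by adding a column. A variable with $k$ rows lies on $k$ lines, and two variables lie on at most one common line. The number of lines of size $k$ is $k\ell_k$, where
\begin{equation}\label{eq:ell}
\ell_k:=\frac1{n+1}\binom mk\binom{n+1}k,\qquad\sum_{k=0}^m\ell_k=\frac1{n+1}\binom{m+n+1}m\leq4\,\Cat.
\end{equation}

\section{Proof of Theorem~\ref{thm:order}}\label{sec:order}

We reveal the allowed matchings one size at a time.

\begin{proposition}\label{prop:level}
Let $3\leq k\leq m$, $s=k-1$, and $t=k$. Every $s$-family $\F$ can be partitioned into at most $3^{1+1800\ell_k/k^2}$ families, each with fewer than $50\ell_k$ variables. Consequently, $\F$ can be partitioned into $2^{O(\ell_k)}$ $k$-families.
\end{proposition}
\begin{proof}
Consider the variables on one line, and delete the added column from each of their reduced cycles. By Lemmas~\ref{lem:values}(3) and~\ref{lem:trees}(3), we always get the same path $L$. Let $u,v$ be its ends. By Lemma~\ref{lem:trees}(2), knowing the value of the variable with added column $\bj$ is the same as knowing the nonempty set $R_\bj:=R_\bj(L)\subset\{u,v\}$.

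Let $x\neq x'$ be variables on this line, with added columns $\bj,\bj'$. Say that $x'$ is \emph{above} $x$, and $x$ is \emph{below} $x'$, if the short matching $\{(u,\bj),(v,\bj')\}$ is allowed. At least one of $x,x'$ is above the other. In each $\sigma\in\F$, a single cell contains all edges from $\bj$ to $R_\bj$ and from $\bj'$ to $R_{\bj'}$. If each of $x,x'$ is above the other, then $R_\bj=R_{\bj'}$. Indeed, otherwise this cell would contain a perfect matching on $\{u,v,\bj,\bj'\}$, hence both of them, and both sets would equal $\{u,v\}$. If $x$ is not above $x'$, then $v\in R_\bj$ forces $R_{\bj'}=\{v\}$. Thus if $v\in R_\bj$, then $R_\bj$ determines the values of all variables above $x$. Symmetrically, if $u\in R_\bj$, it determines those below $x$. We obtain:
\begin{itemize}
\item[($*$)] if $x$ is constant on $\F'\subset\F$, then on each line through $x$, either all variables above $x$ or all variables below $x$ are constant on $\F'$.
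\end{itemize}

Write $X=X(\F)$ and $\ell=\ell_k$. Suppose that $|X|\geq50\ell$, and let $h=\lfloor|X|/(25\ell)\rfloor\geq2$. Given $Y\subset X$, call $x\in Y$ \emph{shallow} on a line through $x$ if fewer than $h$ elements of $Y$ on this line are above $x$, or fewer than $h$ are below $x$. Among any $2h$ variables on a line, one has at least $h$ of the others above it, and one has at least $h$ below it. So each line has fewer than $4h$ shallow elements. Let $Y^\circ$ consist of the elements of $Y$ that are shallow on at most $k/3$ lines. Then
\[|Y\setminus Y^\circ|\leq\frac{4h\cdot k\ell}{k/3}=12h\ell.\]
Hence there exists $x\in(X^\circ)^\circ$.

Split $\F$ into at most three parts according to the value of $x$, and consider one part. By ($*$), at least $2kh/3$ variables $y\in X^\circ$ that share a line with $x$ become constant. For each such $y$, there are at least $2k/3-1\geq k/3$ other lines through $y$, on each of which at least $h$ further variables $z$ become constant. On each such line, all but at most one of these $z$ have two columns outside $x$. Any $z$ of this kind arises from at most four choices of $y$. So the number of variables drops by at least
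\[\frac14\cdot\frac{2kh}3\cdot\frac{k(h-1)}3\geq\frac{k^2h^2}{36}\geq\frac{k^2|X|^2}{90000\,\ell^2}.\]
Thus either no variables remain, or $1/|X|$ grows by at least $k^2/(90000\,\ell^2)$. Repeating this in every part, we reach $|X|<50\ell$ after at most $1+1800\ell/k^2$ rounds. The last assertion follows from Corollary~\ref{cor:encoding} and $\ell_k\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
All matchings of size $1$ are allowed. For two rows $u,v$, write $\bj\preceq\bj'$ if $\bj=\bj'$ or $\{(u,\bj),(v,\bj')\}$ is allowed. Any two columns are comparable. Lemmas~\ref{lem:matchings}(2) and~\ref{lem:trees}(1), applied to the paths $u,\bj,v$, show that $\preceq$ is transitive. So there are at most $n^n$ possibilities for it, and at most $n^{n\binom m2}$ for the allowed matchings of size $2$. Since $\Cat(m,n)$ increases with $m$, it is always at least $n^2/6$, and it is at least $n^5/720$ for $m\geq6$. Therefore
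\begin{equation}\label{eq:size2}
m^2n\log n=O(\Cat/m).
\end{equation}
Applying Proposition~\ref{prop:level} for $k=3,\dots,m$ and using~\eqref{eq:ell} and Lemma~\ref{lem:matchings}(2), we get $\log_2\Sub(m,n)=O(\Cat)$.

In Proposition~\ref{prop:lower}, the term with $k=3$ is at least $(m-1)(n-1)/12$, while the two terms subtracted from $\Cat$ add up to at most $3(m-1)(n-1)/4$. So the sum there is at least $\Cat/10$.
\end{proof}

\section{From cycles to lattice points}\label{sec:packing}

In this section $\F$ is an $s$-family, $8\leq s<t\leq5s/4$, and $w:=t-s$. All cycles considered have size at most $t$.

\begin{definition}
Two distinct variables are \emph{linked} if there are values, one taken by each of them on $\F$, that never occur at the same $\sigma\in\F$. Two variables are \emph{equivalent} if their values determine each other on $\F$.
\end{definition}

Our goal is the following inequality.

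\begin{proposition}\label{prop:packing}
Suppose that each variable is linked to at most $D$ others, where $(2w+1)D<s$. Then the number of equivalence classes of variables is at most
\[\frac{\Vol}{s-(2w+1)D}.\]
\end{proposition}

\subsection{Linked variables}

\begin{lemma}\label{lem:chord}
If $f$ is a chord of a reduced cycle, then $M^0+f$ and $M^1+f$ are not both possible.
\end{lemma}
\begin{proof}
The smaller cycle formed by $f$ has size at most $(t+1)/2\leq s$. Each of its perfect matchings lies in $M^0+f$ or in $M^1+f$. If both were possible, then $f$ would be a shortcut.
\end{proof}

Say that a free cycle $Z$ \emph{constrains} a cycle $Z'$ if there are a value of $Z$ and a perfect matching of $Z'$ such that no $\sigma\in\F$ with this value allows this matching. If $Z'$ is also free, then the variables given by reductions of $Z$ and $Z'$ are linked, provided that they are distinct. Below, $N^0$ and $N^1$ denote the perfect matchings of $Z'$.

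\begin{lemma}\label{lem:line}
Any two variables on a common line are linked.
\end{lemma}
\begin{proof}
Let $Z,Z'$ be reduced cycles on them, with added columns $\bj,\bj'$, and suppose that $Z$ does not constrain $Z'$. By Lemma~\ref{lem:matchings}(3), all four graphs $M^\alpha\cup N^\beta$ are possible. By Lemma~\ref{lem:chord}, no edge of $Z'$ is a chord of $Z$. So $Z-\bj$ and $Z'-\bj'$ are the same path $L$, with ends $u,v$.

We may assume that $\{M^0\}$ is a value of $Z$, that $(u,\bj)\in M^0$, and that $(u,\bj')\in N^0$. Choose $\sigma$ with this value that allows $N^1$. Some cell of $\sigma$ contains $M^0\cup N^1=L+(u,\bj)+(v,\bj')$. The short matching $\{(v,\bj),(u,\bj')\}\subset M^1\cup N^0$ is certain, so this cell contains $(v,\bj)$. Then $M^1$ is allowed in $\sigma$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:key}
Let $Z$ be a free cycle, $Z'$ a cycle, $p\in V(Z)$, and $p'\in V(Z')$. Suppose that
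\begin{enumerate}
\item each $\sigma\in\F$ has a cell $C(\sigma)$ containing $Z-p$, $Z'-p'$, and all perfect matchings of $Z$ and of $Z'$ that are allowed in $\sigma$;
\item $p$ is an interior vertex of a path in $Z$ with at most $2w+2$ edges and with both ends in $V(Z')$.
\end{enumerate}
Then $Z$ constrains $Z'$.
\end{lemma}
\begin{proof}
Suppose not. Let $e^\alpha$ be the edge of $M^\alpha$ at $p$, let $g^\beta$ be the edge of $N^\beta$ at $p'$, and put $H=(Z-p)\cup(Z'-p')$. All four graphs $H+e^\alpha+g^\beta$ are possible, and every matching in $Z\cup Z'$ lies in one of them. Thus every short cycle in $Z\cup Z'$ is certain.

We may assume that $\{M^0\}$ is a value of $Z$. For $\beta=0,1$, choose $\sigma_\beta$ with this value that allows $N^\beta$. The cell $C(\sigma_\beta)$ contains $H+e^0+g^\beta$ and does not contain $e^1$. In particular, $e^1\notin Z'$. The path in (2) has a subpath through $e^1$ that meets $V(Z')$ exactly in its two ends. Closing it up by a shortest arc of $Z'$ gives a cycle $Y$ with at most $2w+2+t\leq2s$ edges. So $Y$ is certain. Its perfect matching that avoids $e^1$ lies in $H+e^0+g^\beta$ for some $\beta$. By exchange, $e^1\in C(\sigma_\beta)$, a contradiction.
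\end{proof}

\subsection{The lattice points of a variable}
Assume the hypothesis of Proposition~\ref{prop:packing}, and fix a reduced cycle on each variable. Let $x$ be a variable with cycle $Z$, row set $I$, and column set $J$.

A column $\bj\in J$ is \emph{bad} if some variable linked to $x$ avoids $\bj$ and has at most one column outside $J$. Such a variable has at least $s$ columns in $J$, so at most $wD$ columns are bad. A row $i\in I$ is \emph{bad} if it is adjacent in $Z$ to a bad column, or if some variable linked to $x$ meets $I$ in exactly $I\setminus\{i\}$. All other rows and columns of $x$ are \emph{good}. There are at least $s-(2w+1)D$ good rows.

\begin{lemma}\label{lem:column}
If $\bj$ is a good column, then $L=Z-\bj$ is certain, and for each $\bc\notin J$ the set $R_\bc(L)$ does not depend on $\sigma\in\F$.
\end{lemma}
\begin{proof}
Suppose that $M^\alpha-\bj$ is not allowed in some $\sigma\in\F$. By Lemma~\ref{lem:minimal}, a minimal subset of it that is not allowed in $\sigma$ is a perfect matching of a free cycle $Z'$. The value of $Z'$ at $\sigma$ excludes $M^\alpha$, so $Z'$ constrains $Z$. A reduction of $Z'$ then shows that $\bj$ is bad. Thus $M^0-\bj$ and $M^1-\bj$ are certain, and so is their union $L$, by Lemma~\ref{lem:matchings}(3).

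Let $L_0$ be the smallest subpath of $L$ that contains the sets $R_\bc(L)$ for all $\sigma\in\F$, and let $\rho,\rho'$ be its ends. If $\rho=\rho'$, we are done. Otherwise, consider the cycle $Z'=L_0+(\rho,\bc)+(\rho',\bc)$. By Lemma~\ref{lem:trees}(1), we have $R_\bc(L)=R_\bc(L_0)$ in every $\sigma\in\F$. If $Z'$ is short, we are done by Lemma~\ref{lem:trees}(2).

Suppose that $Z'$ is not short. Then the path $Z\setminus L_0$ has at most $2w$ edges. Let $C(\sigma)$ be the maximal cell of $I\times[\bar n]$ containing $L$. By Lemma~\ref{lem:trees}(2), applied to $L$ and to $L_0$, it contains all allowed perfect matchings of $Z$ and $Z'$. Lemma~\ref{lem:key}, with $p=\bj$ and $p'=\bc$, shows that $Z$ constrains $Z'$. In particular, $Z'$ is not certain. Each matching in $Z'$ lies in one of the possible graphs $L+(\rho,\bc)$ and $L+(\rho',\bc)$, so $Z'$ is free. A reduction of $Z'$ shows that $\bj$ is bad, a contradiction.
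\end{proof}

\begin{lemma}\label{lem:point}
For each good row $i$ there is a point $b=b(x,i)\in\DZ$ such that
\begin{enumerate}
\item $I\setminus\{i\}\subset\supp b\subset I$;
\item for each $\sigma\in\F$, the cell $C_b(\sigma)$ contains $Z-i$ and all perfect matchings of $Z$ allowed in $\sigma$;
\item if a column $\bc\notin J$ is adjacent to $i$ in one of these cells, then it has no other neighbor in $I$ in any of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e=(i,\bj)\in M^0$ and $e'=(i,\bj')\in M^1$ be the edges of $Z$ at $i$. Both columns are good. Put $L=Z-\bj$ and $L'=Z-\bj'$, and for $\bc\notin J$ put $R_\bc=R_\bc(L)$ and $R'_\bc=R_\bc(L')$. By Lemmas~\ref{lem:column} and~\ref{lem:trees}, the following hold in every $\sigma\in\F$:
\begin{itemize}
\item if $M^1$ is allowed, then some maximal cell of $I\times[\bar n]$ contains $L\cup M^1=Z-e$, and each $\bc\notin J$ has neighborhood $R_\bc$ in it;
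\item if $M^0$ is allowed, then the same is true for $L'\cup M^0=Z-e'$ and the sets $R'_\bc$.
\end{itemize}

We claim that $R_\bc=R'_\bc$, and that this set either equals $\{i\}$ or avoids $i$. Suppose that $i\in R_\bc$ and that $R'_\bc$ contains a row $\rho\neq i$. Consider the cycle that goes from $\bc$ to $i$, then along $Z$ through $\bj$ to $\rho$, and back to $\bc$. One of its perfect matchings lies in $Z-e+(i,\bc)$. The other contains $e$ and lies in the certain graph $L'+(\rho,\bc)$. By exchange, $Z$ is allowed whenever $M^1$ is. In particular, $L$ and $L'$ lie in a common cell of some $\sigma\in\F$, so $R_\bc=R'_\bc$. The symmetric argument now applies and shows that $Z$ is allowed whenever $M^0$ is. Thus $Z$ is certain, a contradiction.

So $i\in R_\bc$ implies $R'_\bc=\{i\}$, and by symmetry $i\in R'_\bc$ implies $R_\bc=\{i\}$. If neither set contains $i$, then both equal $R_\bc(Z-\bj-\bj')$ by Lemma~\ref{lem:trees}(1). This proves the claim.

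Choose $\rho_\bc\in R_\bc$ for each $\bc\notin J$. Adding the edges $(\rho_\bc,\bc)$ to $Z-e'$ and to $Z-e$ gives spanning trees $T^0$ and $T^1$ of $I\times[\bar n]$ with the same row degrees. Define $b$ by subtracting $1$ from these degrees and putting zeros outside $I$. Then $b\in\DZ$, and (1) holds. Given $\sigma\in\F$, choose $\alpha$ such that $M^\alpha$ is allowed. Then $T^\alpha$ lies in a maximal cell of $\sigma$. Attaching the rows outside $I$ as leaves within this cell, we see that it is $C_b(\sigma)$. It contains $Z-i$ and $M^\alpha$, so (2) follows by exchange. The neighbors of $\bc$ in $I$ in this cell form the set $R_\bc$, so (3) follows from the claim.
\end{proof}

\begin{lemma}\label{lem:injective}
If $b(x,i)=b(x',i')$, then $i=i'$ and the variables $x,x'$ are equivalent.
\end{lemma}
\begin{proof}
Let $b$ be this point, and let $Z'$ and $I'$ be the cycle and the row set of $x'$. By Lemma~\ref{lem:point}(1), we have $I\setminus\{i\}\subset I'$ and $I'\setminus\{i'\}\subset I$. Suppose that $I\neq I'$, say $i\notin I'$. Apply Lemma~\ref{lem:key} with $p=i$, $p'=i'$, the cells $C_b(\sigma)$, and the path with four edges centered at $i$. It shows that $x$ and $x'$ are linked, so $i$ is bad. This contradiction proves that $I=I'$.

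By Lemmas~\ref{lem:point}(2) and~\ref{lem:chord}, no chord of $Z$ or of $Z'$ lies in all of the cells $C_b(\sigma)$. Also, each edge of $Z'$ lies in at least one of these cells. So by Lemma~\ref{lem:point}(3), both neighbors of $i$ in $Z'$ belong to $J$.

If $i\neq i'$, then the two edges of $Z'$ at $i$ lie in every $C_b(\sigma)$. They are not chords of $Z$, so they are the two edges of $Z$ at $i$. Then $Z$ is certain, which is false. Hence $i=i'$.

Suppose that an edge $(i,\bj)$ of $Z'$ is not in $Z$. Then both edges of $Z$ at $\bj$ lie in every $C_b(\sigma)$, and at least one of them is a chord of $Z'$. This is impossible, so $Z$ and $Z'$ have the same two edges at $i$. By Lemma~\ref{lem:point}(2), the value of either cycle at $\sigma$ records exactly which of these two edges lie in $C_b(\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:packing}]
Choose one variable in each equivalence class. By Lemma~\ref{lem:injective}, the points $b(x,i)\in\DZ$ are distinct as $x$ runs over the chosen variables and $i$ over their good rows. Each variable has at least $s-(2w+1)D$ good rows.
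\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

The lower bounds follow from Proposition~\ref{prop:lower} and~\eqref{eq:size2}. For the upper bounds, Theorem~\ref{thm:order} lets us assume that $m$ is large. Let $\mathcal A$ be the set of all triangulations and $q=2$, or the set of all subdivisions and $q=3$. We first discard matchings of atypical size.

\begin{lemma}\label{lem:window}
There are integers $s<t$, both equal to $\kappa+O(\sqrt{m\log m})$, such that $\sum_{k>t}\ell_k=O(\Cat/m)$ and $\mathcal A$ can be partitioned into $2^{O(\Cat/m)}$ $s$-families, each with at most $2m^3\Cat$ variables.
\end{lemma}
Since $\kappa\geq m/2$ and $m$ is large, such integers satisfy $s\geq m/3\geq8$ and $t\leq5s/4$.
\begin{proof}
Suppose that $n<m^3$. Take $s=\lfloor\kappa-\sqrt{m\ln m}\rfloor$ and $t=\lceil\kappa+\sqrt{m\ln m}\rceil$. By~\eqref{eq:ell}, the numbers $\ell_k$ are proportional to the probabilities of a hypergeometric distribution with $m$ draws. Its mean $m(n+1)/(m+n+1)$ is within $1$ of $\kappa$. By Hoeffding's inequality \cite{Hoeffding}, a deviation of at least $a$ from the mean has probability at most $2e^{-2a^2/m}$. Hence
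\begin{equation}\label{eq:tails}
\sum_{k\leq s}\ell_k+\sum_{k>t}\ell_k=O(\Cat/m).
\end{equation}
By~\eqref{eq:size2} and Proposition~\ref{prop:level}, $\mathcal A$ splits into $2^{O(\Cat/m)}$ $s$-families. Each has at most $\sum_k\binom mk\binom nk=(m+n)\Cat\leq2m^3\Cat$ variables.

Suppose that $n\geq m^3$. Take $s=m-1$ and $t=m$; here $m-1\leq\kappa\leq m$. For $1\leq k\leq m$ we have
\[\frac{\ell_{k-1}}{\ell_k}=\frac{k^2}{(m-k+1)(n+2-k)}\leq\frac2m.\]
So~\eqref{eq:tails} holds again, and we get $2^{O(\Cat/m)}$ $s$-families as before. By the first assertion of Proposition~\ref{prop:level}, each splits into $2^{O(\Cat/m)}$ parts with fewer than $50\ell_m\leq200\,\Cat$ variables.
\end{proof}

Fix these $s,t$, and put $D=m^{1/4}$.

\begin{lemma}\label{lem:containers}
An $s$-family with at most $2m^3\Cat$ variables can be partitioned into $2^{O(\Cat\cdot m^{-1/4}\log m)}$ families, in each of which every variable is linked to at most $D$ others.
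\end{lemma}
\begin{proof}
For an $s$-family $\F$, write $X=X(\F)$, and let $d$ be the largest number of variables linked to a single variable. Let $\Phi$ be the sum over $x\in X$ of the number of values of $x$ minus one. Then $|X|\leq\Phi\leq2|X|$, and no summand increases when we pass to a subfamily.

If $d>D$, choose a variable $x$ linked to $d$ others. It has at most three values, so one of them excludes a value of at least $d/3$ other variables. Split $\F$ into the subdivisions where $x$ takes this value (a \emph{large step}) and the rest (a \emph{small step}). A large step decreases $\Phi$ by at least $d/3$, and a small step decreases it by at least $1$. Continue in both parts, recomputing the variables and links each time, until $d\leq D$. We must count the leaves of the resulting binary tree.

By~\eqref{eq:ell}, there are at most $4m\,\Cat$ lines. Each variable lies on at least $m/3$ and at most $m$ of them. If $r_\lambda$ is the number of variables on a line $\lambda$, then Lemma~\ref{lem:line} and the Cauchy--Schwarz inequality give
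\[d\,|X|\geq\sum_\lambda r_\lambda(r_\lambda-1)\geq\frac{(m|X|/3)^2}{4m\,\Cat}-m|X|.\]
When $\Phi\geq144\,\Cat$, this yields $d\geq m|X|/(72\,\Cat)$, so a large step multiplies $\Phi$ by at most $1-m/(432\,\Cat)$. Initially $\Phi\leq4m^3\Cat$. So before $\Phi$ falls below $144\,\Cat$, a branch makes at most $4m^3\Cat$ steps, of which $O(\Cat\cdot m^{-1}\log m)$ are large. After that, it makes at most $144\,\Cat$ steps, of which at most $432\,\Cat/D$ are large.

A branch is determined by the positions of its large steps within these two stages. An $N$-element set has at most $(eN/r)^r$ subsets with at most $r$ elements, for $0<r\leq N$. So the logarithm of the number of leaves is
\[O\Bigl(\Cat\cdot\frac{\log^2m}m\Bigr)+O\Bigl(\Cat\cdot\frac{\log D}D\Bigr)=O(\Cat\cdot m^{-1/4}\log m).\qedhere\]
\end{proof}

Lemmas~\ref{lem:window} and~\ref{lem:containers} partition $\mathcal A$ into $2^{O(\Cat\cdot m^{-1/4}\log m)}$ families to which Proposition~\ref{prop:packing} applies. By~\eqref{eq:kappa}, the number of equivalence classes of variables in each of them is at most
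\[\frac{\kappa\cdot\Cat}{\kappa-O(m^{3/4}\sqrt{\log m})}=\bigl(1+O(m^{-1/4}\sqrt{\log m})\bigr)\Cat.\]
There are at most $q$ choices of values for each class. By Corollary~\ref{cor:encoding}, these choices determine the allowed matchings of size at most $t$. By Proposition~\ref{prop:level} and Lemma~\ref{lem:window}, there are then $2^{O(\Cat/m)}$ possibilities for the larger ones. Since a subdivision is determined by its allowed matchings,
\[\log_q|\mathcal A|\leq\bigl(1+O(m^{-1/4}\log m)\bigr)\Cat,\]
as required.\qed

\end{document}
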